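\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}\newcommand{\cN}{\mathcal N}
\newcommand{\GW}{\mathrm{GW}}\newcommand{\DT}{\mathrm{DT}}\newcommand{\res}{\mathrm{res}}
\newcommand{\ev}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Tor}{Tor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
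\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The Gopakumar-Vafa Formula for Orbifolds]{Cyclic Hodge Integrals and the Gopakumar-Vafa Formula for Calabi-Yau Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Gopakumar-Vafa formula for projective Calabi-Yau $3$-orbifolds whose singularities are isolated points and lines of transverse $A_n$ type. The orbifold Gromov-Witten theory, in all genera, is equivalent to a collection of integers, finitely many in each curve class. For isolated singularities, where the hard Lefschetz condition always fails, we show that the same integers compute the orbifold Donaldson-Thomas partition function.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of Results}

The Gromov-Witten (GW) and reduced Donaldson-Thomas (DT) partition functions of a smooth projective Calabi-Yau (CY) threefold are both equal to a plethystic exponential
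\begin{equation}\label{smoothgv}
\Exp\Big(\sum_{\beta\neq0,\ g\geq 0}n_{g,\beta}\,t^{g-1}v^\beta\Big),\qquad t=\big(2\sin\tfrac u2\big)^2=2-q-q^{-1}.
\end{equation}
The Gopakumar-Vafa (GV) invariants $n_{g,\beta}$ are integers, and they vanish for large $g$ when $\beta$ is fixed. We ask what replaces \eqref{smoothgv} for a CY $3$-orbifold $\cX$.

Our answer has two ingredients. To each component of the singular locus we attach a copy of the ring of symmetric functions, together with linear functionals $\ev{-}^\GW$ and $\ev{-}^\res$. They depend only on the normal bundle of the component. The first is built from cyclic Hodge integrals, and the second from the topological vertex of a crepant resolution. We also construct explicit symmetric functions $b_m$, indexed by multisets $m$ of twisted sectors of age one. For $[\bC^3/\bZ_3]$ they are the powers $p_1^m$.

\begin{theorem}[Theorem \ref{thm:main}]
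Let $\cX$ be a projective CY $3$-orbifold whose singular locus is a disjoint union of points and of lines of transverse $A_n$ singularities. There are unique integers $n_{g,\beta,m}$, almost all zero for each $\beta$, such that the GW partition function of $\cX$ is
\[
\Big\langle\Exp\Big(\sum n_{g,\beta,m}\,t^{g-1}b_m\,v^\beta\Big)\Big\rangle^{\GW}.
\]
Applying $\ev{-}^\res$ to the same exponential gives the partition function of a crepant resolution.
\end{theorem}

At an isolated singularity there is a third functional $\ev{-}^\DT$, built from colored plane partitions.

\begin{theorem}[Theorem \ref{thm:dt}]
If the singularities of $\cX$ are isolated, then applying $\ev{-}^\DT$ to the same exponential gives the reduced DT partition function of $\cX$.
\end{theorem}

In particular, GW theory determines DT theory for every projective CY $3$-orbifold with isolated singularities. No analytic continuation is involved: the comparison in each curve class is a finite linear computation.

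The proof has three steps. A weighted degeneration and a dimension count show that, in each curve class, the singularities contribute through finitely many local series. Symmetries of the topological vertex then show that the $\ev{b_m}$ span these series and that their leading coefficients are $1$. Finally we prove that $\ev{-}^\res$ preserves GV integrality, so that the integrality of the $n_{g,\beta,m}$ can be read off from the resolution.

\subsection{Context and Motivation}

Integrality and finiteness in \eqref{smoothgv} are theorems of Ionel-Parker \cite{IP} and Doan-Ionel-Walpuski \cite{DIW}. The equality of GW and DT theory, conjectured in \cite{MNOP}, follows from work of Pardon \cite{Par} and Bridgeland \cite{Bri}.

For orbifolds with transverse $A_n$ singularities, a GW/DT correspondence given by a change of variables was suggested in \cite{BCY} and made precise by Ross-Zong \cite{RZ}. They proved it for local toric surfaces, and Ross completed the toric case \cite{R2}. Type $D$ singularities are treated in \cite{BM}, and the DT crepant resolution conjecture in \cite{BCR}. These correspondences all assume the hard Lefschetz condition, which no isolated threefold singularity satisfies. For points of type $[\bC^3/\bZ_3]$, Toda \cite{Tod} compared the stable pair theories of the orbifold and its resolution by wall-crossing.

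The closest earlier work is by Bryan-Pietromonaco \cite{BP}. They define integral GV invariants from stable pairs for local orbifolds of type $A_n$ whose singular curve is noncompact. They leave open how to formulate the theory when curves can lie in the orbifold locus. Our formula does this for singular lines, and it reduces to theirs when such curves are discarded (Remark \ref{rem:bp}). In physics, the series $\ev{f}^\res$ are known as Wilson loops \cite{HLW}. The idea of expanding the partition function of a compact threefold in Wilson loops is due to Huang-Katz-Klemm-Wang \cite{HKKW}.

We now fix the objects of study.

\subsubsection{Targets}
Throughout, $\cX$ is a smooth Deligne-Mumford threefold with generically trivial isotropy, projective coarse space $X$, trivial canonical bundle and $H^1(\cO_\cX)=0$. Every connected component $S$ of the locus of nontrivial isotropy is assumed to be one of the following:
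\begin{itemize}
\item a \emph{point}, whose isotropy is then cyclic \cite{YY};
\item a \emph{line}, that is, a $\bZ_r$ gerbe over $\bP^1$ with transverse $A_{r-1}$ singularities.
\end{itemize}
For each $S$ we order the eigencoordinates $z_1,z_2,z_3$ and choose a generator $\xi$ of the isotropy group $\bZ_r$ acting with weights $(1,a,b)$, where $a,b\geq 0$ and $1+a+b=r$. For a line, $z_3$ is the coordinate along $S$ and $b=0$. Let $J_S$ be the set of elements of age one, and let $J=\bigsqcup_SJ_S$. In Section \ref{sec:toric} we fix a projective crepant resolution $\pi:Y\to X$. Its exceptional divisors $D_c$ are indexed by $c\in J$.

\subsubsection{Gromov-Witten Theory}
Curve classes are numerical classes on coarse spaces. For $n\in\bN^J$, let $N_{g,n,\beta}(\cX)$ be the connected genus $g$ invariant with $n_c$ insertions of the fundamental class of the sector $c$. We set
\begin{align*}
Z^\GW(\cX)&:=\exp\sum_{\beta\neq0,\,g,\,n}N_{g,n,\beta}(\cX)\,u^{2g-2}\frac{x^n}{n!}v^\beta,\\
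Z^\res(\cX)&:=\exp\sum_{\pi_*\alpha\neq0,\,g}N_{g,\alpha}(Y)\,u^{2g-2}v^{\pi_*\alpha}\prod_{c\in J}s_c^{D_c\cdot\alpha}.
\end{align*}

\subsubsection{Donaldson-Thomas Theory}
Suppose every $S$ is a point. A substack $Z$ of dimension at most one has a curve class $\beta$, an Euler characteristic $\chi=\chi(\cO_Z)$, and local classes $\ell_S=\sum_i(-1)^i\Tor_i(\cO_Z,\cO_S)$ in the representation rings of the isotropy groups. By Riemann-Roch these data determine its numerical class. We define $Z^\DT(\cX)$ to be
\[
\sum_{\beta,\chi,\ell}\deg\,[\Hilb(\cX;\beta,\chi,\ell)]^{vir}\,(-q)^\chi\,\mathbf q^\ell\,v^\beta
\]
divided by its $\beta=0$ part. Up to a monomial change of variables and signs, this is the reduced partition function of \cite{BCY}.

\subsection{Plan of the Paper}

Section \ref{sec:defs} defines the functionals and the $b_m$ and states the theorems. Section \ref{sec:deg} contains the degeneration argument. Section \ref{sec:leading} computes leading terms on the resolution, and Section \ref{sec:int} proves two integrality statements. The pieces are assembled in Section \ref{sec:gluing}. Standard Fock space identities are collected in Appendix \ref{sec:fock}.

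\section{Definitions and Notations}\label{sec:defs}

\subsection{Symmetric Functions}

We write $\{x\}$ for the fractional part of a real number, and we set
\[
q=e^{\sqrt{-1}u},\qquad \delta_k:=q^{k/2}-q^{-k/2},\qquad t_k:=-\delta_k^2\in\bZ[t],\qquad t=t_1.
\]
Let $\Lambda$ be the ring of symmetric functions over $\bZ$. The power sum, elementary, complete, monomial and Schur functions are $p_k$, $\mathsf e_k$, $\mathsf h_k$, $\mathsf m_\mu$ and $\mathsf s_\lambda$. Square brackets denote plethystic substitution, and $\lambda'$ is the transpose of $\lambda$. The Adams operation $\Psi_k$ sends $p_l$ to $p_{kl}$ and raises each of the variables $q^{1/2},s,v,y$ to the $k$th power. We put $\Exp(f):=\exp\sum_{k\geq1}\Psi_k(f)/k$.

\subsection{The Resolution}\label{sec:toric}

Let $\Delta_S$ be the triangle with vertices $(0,0)$, $(0,1)$, $(r,-b)$. It is the toric diagram of $[\bC^3/\bZ_r]$. Its edge from $(0,0)$ to $(0,1)$, which we call the \emph{base}, corresponds to the $z_1$-axis. The set $J_S$ is the set of lattice points of $\Delta_S$ other than the vertices, and $c=\xi^k$ has first coordinate $k(c)=k$. In particular $\xi=(1,0)$.

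Let $h$ be the Euclidean norm on $\bR^2$, minus the linear function which makes it vanish at the vertices of $\Delta_S$. Let $h'$ be a small generic strictly convex perturbation of $h$ which also vanishes at the vertices. We require the numbers $h'(c)$, $c\in J$, to be linearly independent over $\bQ$. The heights $h'$ induce a triangulation of $\Delta_S$ which uses every lattice point and refines the subdivision induced by $h$.

We define $Y$ by this triangulation, using fixed formal eigencoordinates at the points. Along a line it is the minimal resolution. The $\bR$-divisor $\sum h'(c)D_c$ is $\pi$-ample.

A monomial $s^m$, $m\in\bZ^J$, has $h$-degree $\sum m_ch(c)$ and $h'$-degree $\sum m_ch'(c)$. For a ring $A$, let $A\{s\}$ be the ring of series $\sum a_ms^m$ with finitely many terms below any given $h'$-degree. Then $Z^\res(\cX)\in\bQ((u))\{s\}[[v]]$. We order monomials first by $h$-degree and then by $h'$-degree. This is a total order, and the \emph{leading term} of a series is its smallest term.

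\begin{definition}
A series is \emph{admissible} if it equals $\Exp(F/t)$, where $F$ has no constant term and the coefficient of each monomial in $F$ lies in $\bZ[t]$.
\end{definition}

The theorems of \cite{IP,DIW}, applied to $Y$, say that $Z^\res(\cX)$ is admissible.

\subsection{The Local Picture}

The total space $\cN_S$ of the normal bundle of $S$ is a toric CY orbifold. For a point its diagram is $\Delta_S$. For a line the normal bundle splits, and the diagram is the union of $\Delta_S$ with a triangle $(0,0),(r,0),(l,-1)$ for some $l\in\bZ$.

Let $\cU_{S,N}$ be obtained from $\cN_S$ by adding the triangles
\[
(0,0),\ (1-i,1),\ (-i,1),\qquad 1\leq i\leq N.
\]
It is the canonical bundle of a quasi-projective toric orbifold surface. The edges from $(0,0)$ to $(-i,1)$, $0\leq i<N$, give a chain of compact curves $C_i$, and $C_0$ is the closure of the $z_1$-axis. We write $y_i:=v^{C_0+\dots+C_{i-1}}$. On $\cU_{S,N}$ the letter $v$ then refers only to the class of $S$, and it is absent if $S$ is a point.

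Let $\star$ be $\GW$, $\res$, or (for a point) $\DT$. We define $Z^\star(\cU_{S,N})$ by localization with respect to the two-dimensional torus preserving the volume form. Let $K^\star_{S,N}$ be its quotient by the partition function of the chain $C_1,\dots,C_{N-1}$. We will see in Proposition \ref{prop:transfer} that $K^\star_{S,N}$ is independent of the torus weights, that it is a symmetric power series in the $y_i$, and that setting $y_N=0$ gives $K^\star_{S,N-1}$.

\begin{definition}\label{def:functional}
The \emph{vertex functional} $\ev{-}^\star$ is the $\bQ(t)$-linear map on $\Lambda\otimes\bQ(t)$ such that, for all $N$,
\[
K^\star_{S,N}=\ev{\Exp\big(p_1\,(y_1+\dots+y_N)/t\big)}^\star=\sum_\mu\ev{\mathsf h_\mu[p_1/t]}^\star\,\mathsf m_\mu(y).
\]
On $\Lambda_\cX:=\bigotimes_S\Lambda$ we use the product of these functionals, extended linearly over series in $v$. We write $\ev{-}^\star_0$ for the restriction to $v=0$.
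\end{definition}

\begin{remark}
The gluing formulas of \cite{R1,BCY} make the functionals explicit. For a point, $\ev f^\GW$ is a finite combination of generating series of one-partition cyclic Hodge integrals. Likewise $\ev f^\DT$ is a finite combination of signed generating series of $\bZ_r$-colored plane partitions with one infinite leg. For a line, $\ev f^\GW$ is assembled from the two-leg vertices evaluated by loop Schur functions in \cite{RZ}.
\end{remark}

\subsection{The Basis}

We use the operators $\cE_{i,j}$ of Appendix \ref{sec:fock}. To a symmetric function $f$ we associate the covector
\[
f^\flat:=\langle\emptyset|\,f\big(p_k=\delta_k\cE_{-k,0}\big).
\]
For $\gamma=(k,n)$ with $k>0$ and $j=\gcd(k,n)$, define an operator $\Pi_\gamma$ on $\Lambda\otimes\bQ(q^{1/2})$ by
\[
(\Pi_\gamma f)^\flat:=(-1)^{k+n+j}\,\delta_j\,f^\flat\,\cE_{-k,n}.
\]
It raises degree by $k$. Operators with parallel indices commute, and $\Pi_{(k,0)}$ is multiplication by $p_k$.

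\begin{definition}
Write $c\in J_S$ as $j\gamma$ with $\gamma$ primitive. Let $B_c$ be the operator obtained from $\mathsf e_j$ by substituting $p_l=\Pi_{l\gamma}$. For $m\in\bN^{J_S}$, let $b_m$ be the result of applying the operators $B_c^{m_c}$ to $1$, starting with the $c$ of largest slope and ending with those of smallest slope. For $m\in\bN^J$, let $b_m$ be the tensor product of these elements over $S$.
\end{definition}

The function $b_m$ is homogeneous of degree $\deg m:=\sum m_ck(c)$. Its coefficients lie in $\bZ[t]$ by Lemma \ref{lem:bint}.

\subsection{The Correspondence}

\begin{theorem}\label{thm:main}
There are integers $n_{g,\beta,m}$, indexed by $g\geq0$, effective $\beta\neq0$ and $m\in\bN^J$, with finitely many nonzero for each $\beta$, such that
\begin{equation}\label{main}
Z^\star(\cX)=\Big\langle\Exp\Big(\sum_{g,\beta,m}n_{g,\beta,m}\,t^{g-1}b_m\,v^\beta\Big)\Big\rangle^\star
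\end{equation}
for $\star=\GW$ and for $\star=\res$. Either identity determines the $n_{g,\beta,m}$, even among rational numbers with the same finiteness property.
\end{theorem}

\begin{theorem}\label{thm:dt}
If every $S$ is a point, then \eqref{main} holds with the same integers for $\star=\DT$.
\end{theorem}

\begin{remark}
The integers are defined relative to the ordering of the eigencoordinates, much as open invariants are defined relative to a framing. We do not treat singular curves of positive genus or curves along which the isotropy jumps. We also do not claim that $Z^\DT(\cX)$ alone determines the integers.
\end{remark}

\begin{remark}\label{rem:bp}
For a line, $b_m=\prod_j\mathsf e_j^{m_j}$. The proof of Proposition \ref{prop:leading} shows that $\ev f_0^\res$ is the evaluation of $f$ on the maximal torus of $SL_r$. Thus, when curves in the singular locus are discarded, \eqref{main} becomes the expansion in fundamental characters found in \cite{BP}.
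\end{remark}

\subsection{An Example}

A general hypersurface of degree $18$ in $\bP(1,1,1,6,9)$ has one singular point, of type $[\bC^3/\bZ_3]$. Its resolution is an elliptic fibration over $\bP^2$, and the exceptional divisor is the section. Let $\phi$ be the fiber class, and let $Q=s^{-3}$ be the monomial of a line in the section. The local series is $K^\res=\Exp(G/t)$ with
\[
G=s(1-2Q+\cdots)\,p_1(y)+s^2\big(Q\,\mathsf e_2(y)+\cdots\big)+\cdots.
\]
The GV polynomial $\sum_g n_gt^g$ of $Y$ is $540+3t$ in the classes $\phi$ and $2\phi$. So the exponent in \eqref{main} begins
\[
\frac{540+3t}{t}\,\big(p_1v+p_1^2v^2\big)+O(v^3).
\]
This determines all invariants of the three theories in degrees one and two. For instance, the GV polynomial of $Y$ in the class of $2\phi$ plus a line must be
\[
(540+3t)(t-4)+\mathsf e_2[540+3t]=143370+2142\,t+9\,t^2,
\]
in agreement with \cite{HKK}.

\section{Relations via Degeneration}\label{sec:deg}

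In this section we separate the singularities from the rest of the threefold. The method of comparing birational threefolds by degeneration and a dimension count goes back to Li-Ruan \cite{LR}.

\subsection{Targets}

Give the coordinates normal to $S$ the weights $w_1=r-1$ and $w_i=1$ for $i>1$, and let $|w|$ be the sum of the weights. Along a line the resulting filtration is independent of the coordinates, because any function with the character of $z_1$ has weight at least $r-1$.

Form the stack-theoretic weighted blowup of $\cX\times\bA^1$ along each $S\times0$, giving the coordinate of $\bA^1$ weight one. The total space is smooth, and the central fiber is a transverse union
\[
\tilde\cX\cup_E\cP.
\]
Here $\tilde\cX$ is the weighted blowup of $\cX$, with exceptional divisor $E$, and $\cP$ is the weighted projective completion of the weighted normal cone.

For a point, and for a line with $r=2$, this cone is $\cN_S$. For the other lines its transition functions have the form $(z_1,z_2)\mapsto(Az_1+Bz_2^{r-1},Cz_2)$. Scaling $B$ to zero deforms the cone to $\cN_S$ without changing relative invariants, so we may assume it equals $\cN_S$.

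The strict transform of $S\times\bA^1$ is disjoint from $E$. Resolving the coarse space along it, by the chosen triangulation, gives a degeneration of $Y$ to $\tilde\cX\cup_E\hat\cP$, where $\hat\cP$ is crepant over $\cP$. The pair $(\tilde\cX,E)$ is the same in the two degenerations. All of this applies equivariantly to $\cU_{S,N}$.

We use the degeneration formulas of Abramovich-Fantechi \cite{AF} in GW theory and of Zhou \cite{Zho} in DT theory. Each expresses the disconnected invariants of the general fiber as a sum, over relative conditions along $E$, of products of disconnected relative invariants of the two pieces with Poincar\'e dual insertions. The multiplicities depend only on the relative conditions. The formulas hold for virtual cycles, and on $\cU_{S,N}$ we use their localized equivariant form.

\subsection{Gromov-Witten Theory}

Let $R_S:=\bQ[W_c:c\in J_S]$, graded by $\deg W_c=k(c)$, and let $R:=\bigotimes_SR_S$. Let $\bF$ be the field of Laurent series in $u$ whose coefficients are rational functions of the torus weights.

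\begin{proposition}\label{prop:gw}
There are linear maps
\[
I^\GW:R\to\bQ((u))[[x,v]],\qquad I^\res:R\to\bQ((u))\{s\}[[v]],
\]
which are products over $S$ of maps depending only on $\cN_S$, with the following properties.
\begin{enumerate}[(a)]
\item There is $\Phi\in(R\otimes\bQ((u)))[[v]]$ such that $Z^\star(\cX)=I^\star(\Phi)$ for both values of $\star$.
\item For each Laurent monomial $y^\mu$ of total degree $k$, there is $\Phi_\mu\in(R_S\otimes\bF)[[v]]$ such that $I^\star(\Phi_\mu)$ is the coefficient of $y^\mu$ in $K^\star_{S,N}$ for both values of $\star$. Moreover $\Phi_\mu|_{v=0}$ has degree at most $k$.
\item The map $I^\GW|_{v=0}$ is injective on $R\otimes\bQ((u))$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The dimension count.} Consider relative stable maps to $(\cP,E)$ or $(\hat\cP,E)$ whose interior markings have age one. A relative marking has a contact order $\nu\in\bQ_{>0}$ and maps to a sector $F$ of $E$. On both targets the volume form has a pole of order $|w|+1$ along $E$, so the logarithmic tangent bundle has first Chern class $|w|E$. Hence the virtual dimension is the sum of $\dim F+\kappa$ over the relative markings, where
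\[
\kappa:=|w|\nu+1-\age(F)-\dim F.
\]

The pair $(F,\nu)$ determines the monodromy $g\in\bZ_r$ around the marking. Let $\theta_i\in[0,1)$ be its phases in the normal directions. We choose the sign so that $z_i$ is $\zeta^{\theta_i}$ times a meromorphic function of $\zeta$, where $1/\zeta$ is a coarse coordinate at the marking. Then
\[
\age(F)=\sum_i\{w_i\nu-\theta_i\},\qquad \dim F=\dim S-1+\#\{i:w_i\nu-\theta_i\in\bZ\},
\]
and the last set is nonempty. There are $3-\dim S$ normal directions, so
\[
\kappa=\age(g)-1+\sum_i\lceil w_i\nu-\theta_i\rceil.
\]
Each ceiling is nonnegative, and each is positive if $g=1$. Thus $\kappa\geq0$. Equality holds exactly when $g=c\in J_S$ and
\begin{equation}\label{contact}
\nu=\nu_c:=\min_i\frac{\theta_i}{w_i}=\frac{k(c)}{r(r-1)}.
\end{equation}

A relative invariant of $\cP$ or $\hat\cP$ therefore vanishes unless every relative marking is of this type and carries the class of a point of $F$. The same holds equivariantly, for homogeneous lifts of a basis of $H^*(F)$. Indeed, the targets are proper, so an integral of negative degree vanishes and one of degree zero equals its nonequivariant value.

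Let $I^\star(W^m)$ be the disconnected relative series with $m_c$ such markings of type $c$. We weight a connected curve of genus $g$ with $l$ relative markings by $u^{2g-2+2l}$. We divide by the $v=0$ part of the series without relative markings.

\emph{Proof of (a).} Let $\Phi$ collect the invariants of $(\tilde\cX,E)$ with the dual insertions, together with the gluing multiplicities. The divisor $-E$ is ample over $X$. So the total contact order is bounded for each $\beta$, and each coefficient of $\Phi$ is a polynomial in $W$. For the same reason, only constant maps to $\tilde\cX$ contribute to $\beta=0$. Dividing the degeneration formula by its $\beta=0$ part gives (a).

\emph{Proof of (b).} Apply the same argument to $\cU_{S,N}$. At $v=0$, a torus-fixed map to the blowup is supported on three kinds of curves. The strict transform of $C_0$ has $E$-degree $1/r(r-1)$. The curves $C_1,\dots,C_{N-1}$ have $E$-degree zero. Curves in the fibers of $E\to S$ have negative $E$-degree. The multiplicity of $C_0$ is $k$, so the total contact order is at most $k/r(r-1)$. By \eqref{contact} this is the required bound. Dividing by the partition function of the chain, which has total degree zero in $y$, preserves it.

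\emph{Proof of (c).} At $v=0$, the series $I^\GW(W^m)$ has no negative powers of $u$. Its value at $u=0$ is a nonzero multiple of $\prod_c\varphi_c(x)^{m_c}$, where $\varphi_c$ is the genus zero series with one relative marking, of type $c$. It suffices to show that $\varphi_c=A_cx_c+O(x^2)$ with $A_c\neq0$. The $\varphi_c$ are then algebraically independent, and a linear relation over $\bQ((u))$ would contradict this at its lowest order in $u$.

By monodromy, a genus zero map with at most one interior marking has exactly one, of type $c$. Follow the chain of components from this marking to the relative marking, and take the first component which is nonconstant in $\cP$. It meets $S$ at a point $\zeta=0$. Each $z_i$ is $\zeta^{\theta_i}$ times a rational function regular at $0$, so a nonzero $z_i$ has poles of total order at least $\theta_i$. The $E$-degree of this component is therefore at least $\nu_c$, which is the total degree.

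Since $E$ is ample on the fibers of $\cP\to S$, stability leaves no other components. The map is $z_i=\alpha_i\zeta^{\theta_i}$, with $\alpha_i=0$ unless $\theta_i=w_i\nu_c$. Thus the moduli space is finite and surjective over $F$. It has the expected dimension, so its virtual class is effective and $A_c>0$.
\end{proof}

\subsection{Donaldson-Thomas Theory}

\begin{proposition}\label{prop:dtdeg}
Suppose every $S$ is a point. There are graded vector spaces $R'_S$, whose dimension in each degree is at most that of $R_S$, and maps $I^\DT$ and $I^\res$ on $R'=\bigotimes_S R'_S$, for which (a) and (b) of Proposition \ref{prop:gw} hold with Laurent series in $q$ in place of Laurent series in $u$.
\end{proposition}

\begin{proof}
By \cite{Par,Bri} for $Y$, and by \cite{MNOP,MOOP} for the toric models, the $q$-expansion of $Z^\res$ is the DT partition function of the resolution divided by its exceptional part. So we may apply the DT degeneration formula on both sides.

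A relative condition is now a cohomology class on a component $H$ of the Hilbert scheme of points of the orbifold surface $E$. Such a component is smooth and projective. All stacky points of the two pieces lie on $E$, apart from the origin of $\cP$. By Riemann-Roch, the numerical class of a relative substack is determined by its curve class, its Euler characteristic, the component $H$, and (on $\cP$) the local class at the origin. As before, finitely many $H$ occur for each $\beta$.

The virtual dimension of a substack $Z$ is
\[
\chi(\cO,\cO_Z)+\chi(\cO_Z,\cO)-\chi(\cO_Z,\cO_Z).
\]
On $\cP$ and $\hat\cP$ the canonical bundle is trivial away from $E$. By Riemann-Roch this number therefore depends only on $H$, and it is the same for both targets. Write it as $\dim H+\kappa(H)$.

Let $R'_S$ be spanned by the components with $\kappa(H)=0$, graded by $r(r-1)$ times the $E$-degree of the curve class. We show that $\kappa\geq0$ and that $R_S'$ satisfies the dimension bound. The proofs of (a) and (b) then apply unchanged.

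\emph{Step 1: a formula for $\kappa$.} A torus-fixed point of $H$ consists of partitions $\lambda^1,\lambda^2,\lambda^3$ at the coordinate points of $E$. Take $Z$ to be the cone over it, a union of three thickened axes. The axes meet only at the origin, where cross terms cancel by Serre duality. So the virtual dimension is a sum over the axes.

An axis with partition $\lambda$ contributes the Euler characteristic of the bundle with fiber $T_\lambda\Hilb(\bC^2)$ associated to its normal bundle. This bundle is a sum of $|\lambda|$ pairs $L\oplus L'$, with $L\otimes L'$ the determinant of the normal bundle. Put $d(L):=\deg L-\age_0L$, where $\age_0$ is the age at the origin. Then $\chi(L)=\lfloor d(L)\rfloor+1$, and $L$ contributes to $\dim H$ exactly when $d(L)\in\bZ$. Therefore
\[
\kappa(H)=\sum_L\lceil d(L)\rceil.
\]

The ages of $L$ and $L'$ at the origin lie in $[0,1-\frac1r]$, and their sum is $-\frac1r$ modulo $1$. So the sum equals $1-\frac1r$. On the second and third axes the normal bundle has degree one. There $d(L)+d(L')=\frac1r$, and each pair contributes at least $1$ to $\kappa$.

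For the first axis, put
\[
\nu=\frac1{r(r-1)},\qquad\alpha_2=\frac ar-\nu,\qquad\alpha_3=\frac br-\nu,\qquad\sigma=\alpha_2+\alpha_3<1.
\]
The normal bundle has degree $2\nu$, so $d(L)+d(L')=-\sigma>-1$ and each pair contributes at least $0$. This proves $\kappa\geq0$.

If $\kappa(H)=0$, then $\lambda^2=\lambda^3=\emptyset$, and $H$ has degree $k=|\lambda^1|$. The isotropy group at the first coordinate point of $E$ is generated by an element $\tau$ acting on the chart $\bC^2$ with phases $(\alpha_2,\alpha_3)$. It acts on $L$ with phase $\{-d(L)\}$, so
\[
\kappa(H)=\age\big(\tau,T_{\lambda^1}\Hilb^k(\bC^2)\big)-k\sigma.
\]
Hence $H$ contains, as an open subset, a component of $\Hilb^k(\bC^2)^\tau$ on which $\tau$ has age $k\sigma$. It remains to count such components.

\emph{Step 2: the count.} For a finite group acting on a smooth variety, freely in codimension one, the orbifold $E$-function equals the stringy $E$-function of the quotient, and the latter is a crepant birational invariant \cite{Bat}. Let $\tau^{-1}$ act on $\bC^M$ by the scalar $e^{2\pi\sqrt{-1}\nu}$. We apply the theorem to the crepant morphism
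\[
\big(\Hilb^k(\bC^2)\times\bC^M\big)/\langle\tau\rangle\longrightarrow\big(\bC^{2k}\times\bC^M\big)/(\mathfrak S_k\times\langle\tau\rangle).
\]
For large $M$, distinct powers of $\tau$ contribute in disjoint ranges of degree, so the contributions of $\tau^{-1}$ agree. Up to a common shift, a fixed component $F$ contributes with top degree
\[
\dim F+\age(\tau^{-1})=2k-\age(\tau)
\]
and with top coefficient $1$. Thus the minimal age of $\tau$ on $\Hilb^k(\bC^2)$, and the number of components attaining it, can be computed from the conjugacy classes $(\varrho,\tau)$ with $\varrho\in\mathfrak S_k$.

A cycle of length $j$ in $\varrho$ contributes
\[
\{j\alpha_2\}+\{j\alpha_3\}+j(1-\sigma)-1
\]
to $\age(\varrho,\tau)-k\sigma$. Since $1-\sigma=\frac1r+2\nu$, this is positive for $j\geq r$. For $j<r$ we have $j\nu\leq\frac1r$, and it equals $\age(\xi^j)-1$. So the minimal age is $k\sigma$. It is attained once for each partition of $k$ into parts $k(c)$, $c\in J_S$. The number of such partitions is the dimension of $R_S$ in degree $k$.
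\end{proof}

\section{Computation of Leading Terms}\label{sec:leading}

In this section we fix $S$ and study $\ev{-}^\res$.

\subsection{The Topological Vertex}

The partition function of a smooth toric CY threefold is given by the following rule \cite{AKMV,LLLZ,MOOP}, in the conventions of \cite{Kon}. Each triangle $T$, with its edges ordered counterclockwise, carries the vector $|C\rangle$ in the third tensor power of Fock space with coefficients
\[
C_{\lambda\mu\nu}=\nabla(\nu)\,\mathsf s_\mu(q^\rho)\sum_\eta\mathsf s_{\lambda/\eta}(q^{\mu'+\rho})\,\mathsf s_{\nu'/\eta}(q^{\mu+\rho}).
\]
Here $\rho=(-\frac12,-\frac32,\dots)$ and $\nabla(\nu)=\prod_{(i,j)\in\nu}q^{j-i}$. This vector is cyclically symmetric \cite{ORV}.

Boundary edges carry the empty partition. Suppose an edge $e$ separates $T$ from $T'$, and let $d,d_+,d_-$ be the counterclockwise edge vectors of $T$, starting with $e$. Those of $T'$ are then $-d,\ -d_++nd,\ -d_--nd$ for some integer $n$. The two factors at $e$ are contracted by the pairing
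\[
\big(|\lambda\rangle,|\mu\rangle\big)_e=\begin{cases}\big((-1)^{n+1}Q_e\big)^{|\lambda|}\nabla(\lambda)^n&\mu=\lambda',\\0&\text{otherwise,}\end{cases}
\]
where $Q_e$ is the monomial of the corresponding curve. Konishi \cite{Kon} proved that the resulting series in the $Q_e$ is always admissible.

Let $|V\rangle=\sum V_\lambda|\lambda\rangle$ be the result of applying this rule to the resolution of $\cN_S$, with the factor at the base left uncontracted.

\begin{lemma}\label{lem:strip}
The series $K^\res_{S,N}$ is admissible, symmetric in the $y_i$, and compatible with setting $y_N=0$. For $f$ homogeneous of degree $k$,
\[
\ev f^\res=s_\xi^k\,\frac{f^\flat|V\rangle}{V_\emptyset|_{v=0}}.
\]
\end{lemma}

\begin{proof}
The series is a quotient of toric partition functions, so it is admissible.

Order the edges of each added triangle as right, top, left. The top edge carries the empty partition. We have $n=-1$ at $C_1,\dots,C_{N-1}$, which cancels the factors $\nabla(\nu)$. By the skew Cauchy identities, the added triangles, with $\lambda$ on the first edge, contribute
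\[
\mathsf s_\lambda\Big(q^\rho,\frac{y_2}{y_1}q^\rho,\dots,\frac{y_N}{y_1}q^\rho\Big)
\]
times the partition function of the chain. At $C_0$ we have $n=0$ and $Q_e=y_1s_\xi$. Since $p_k(q^\rho)=1/\delta_k$, we obtain
\[
V_\emptyset|_{v=0}\cdot K^\res_{S,N}=\langle\emptyset|\exp\Big(-\sum_k\frac{s_\xi^k\,p_k(y)}{k\,\delta_k}\,\cE_{-k,0}\Big)|V\rangle.
\]
As $-1/\delta_k=\delta_k/t_k$, the lemma follows from Definition \ref{def:functional}.
\end{proof}

\subsection{Ward Identities}

The symmetry in the next lemma is known in several forms \cite{ADKMV,AFS,DP}. We include a proof in order to fix the signs.

\begin{lemma}\label{lem:ward}
For integers $a_1,a_2,a_3$, not all zero, with $a_1+a_2+a_3=0$,
\[
\sum_{i\in\bZ/3}(-1)^{a_{i-1}}\,\cE^{(i)}_{a_i,-a_{i+1}}|C\rangle=0,
\]
where the superscript indicates the tensor factor.
\end{lemma}

\begin{proof}
Fix the partition $\mu$ in the second factor, and identify the first and third factors with symmetric functions in alphabets $A$ and $A'$. Up to a scalar, $|C\rangle$ is obtained by applying $\nabla\omega$ in the third factor to
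\[
\Exp\big(A\,q^{\mu'+\rho}+AA'+A'\,q^{\mu+\rho}\big).
\]
This expression is annihilated by
\[
\frac{\partial}{\partial p_1(A)}-p_1(A')-p_1(q^{\mu'+\rho})\quad\text{and}\quad\frac{\partial}{\partial p_1(A')}-p_1(A)-p_1(q^{\mu+\rho}).
\]
The numbers $p_1(q^{\mu'+\rho})$ and $p_1(q^{\mu+\rho})$ are the eigenvalues of $-\cE_{0,-1}$ and $\cE_{0,1}$ on $|\mu\rangle$. By \eqref{conj}, we obtain the lemma for $(a_1,a_2,a_3)=\pm(1,0,-1)$. Cyclic symmetry gives it for the cyclic permutations of these vectors.

By \eqref{comm}, the commutator of the operators for two nonparallel vectors is a nonzero multiple of the operator for their sum. Every nonzero vector is reached by such additions.
\end{proof}

For the rest of this section we set $v=0$. For a line, the triangles below $\Delta_S$ then contribute a factor which cancels in Lemma \ref{lem:strip}. So in both cases we may compute $|V\rangle$ from $\Delta_S$ alone.

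Put $s_p=1$ at the vertices $p$ of $\Delta_S$. For a triangle $T$, extend $p\mapsto s_p$ from the vertices of $T$ to an affine map from $\bZ^2$ to the group of monomials. Let $\gamma\mapsto s_T^\gamma$ be its linear part. For an edge $e$ of $T$ and $\gamma\neq0$, define an operator on the corresponding factor by
\[
L^{T,e}_\gamma:=s_T^\gamma\,(-1)^{\det(\gamma,d_-)}\,\cE_{\det(\gamma,d),\,-\det(\gamma,d_+)}.
\]

\begin{lemma}\label{lem:current}
We have $\sum_{e\subset T}L_\gamma^{T,e}|C\rangle=0$. If $e$ separates $T$ from $T'$, then for all vectors $\phi,\phi'$,
\[
(L_\gamma^{T,e}\phi,\phi')_e+(\phi,L_\gamma^{T',e}\phi')_e=0.
\]
\end{lemma}

\begin{proof}
The first statement is Lemma \ref{lem:ward}. For the second, let $i=\det(\gamma,d)$. By \eqref{conj},
\[
(\cE_{i,j}\phi,\phi')_e=-(-1)^{ni}Q_e^{\,i}\,(\phi,\cE_{-i,-j-ni}\phi')_e.
\]
The affine maps of $T'$ and $T$ agree on $e$, and their ratio is $Q_e$ at the third vertex of $T'$. Hence $s_{T'}^\gamma=Q_e^{\,i}s_T^\gamma$. Now substitute the edge vectors of $T'$ into the definition of $L_\gamma^{T',e}$.
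\end{proof}

\subsection{Leading Terms}

\begin{proposition}\label{prop:leading}
The leading term of $\ev{b_m}^\res_0$ is $s^m$, with coefficient $1$.
\end{proposition}

\begin{proof}
The idea is to use Lemma \ref{lem:current} to move each operator from the base to the ray in its own direction. Convexity will show that all other resulting terms have larger $h$-degree.

\emph{Step 1: convexity.} Let $\hat h$ be the lower convex hull of the values of $h$ at the lattice points of $\Delta_S$. It agrees with $h$ at those points, and it is affine on each triangle $T$. Let $l_T$ be its linear part there. Then $s_T^\gamma$ has $h$-degree $l_T(\gamma)$, and every $Q_e$ has nonnegative $h$-degree. Since $\hat h$ is convex and $\hat h(0)=0$,
\begin{equation}\label{convex}
l_T(p)\geq\hat h(p)>h(p)\qquad\text{for $p$ in the interior of $T$.}
\end{equation}
The strict inequality is the triangle inequality for the norm.

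Let $\gamma\in J_S$ be primitive, and let $\gamma,2\gamma,\dots,N_\gamma\gamma$ be its multiples in $\Delta_S$. The linear function supporting $h$ at $\gamma$ touches it only along the ray through $\gamma$. So the segment $[0,N_\gamma\gamma]$ is an edge of the subdivision induced by $h$. It consists of $N_\gamma$ edges of the triangulation, which we call \emph{ray edges}. If $S$ is a point, they are interior edges and their $Q_e$ have positive $h$-degree. If $S$ is a line, they are boundary edges.

Let $U_\gamma$ be the set of triangles $T$ which lie above the line $\bR\gamma$ and satisfy $l_T(\gamma)\leq h(\gamma)$. It has the following properties.
\begin{enumerate}[(i)]
\item It contains the triangle above each ray edge, where equality holds. It also contains the triangle on the base, since for that triangle $l_T\leq\hat h$.
\item Suppose $T\in U_\gamma$ and $T'\notin U_\gamma$ share an edge which is not a ray edge. Then $l_{T'}(\gamma)>h(\gamma)$. If $T'$ lies above the line, this is the definition. Otherwise the line meets the interior of $T'$, and it follows from \eqref{convex}.
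\item If $\gamma'$ has larger slope than $\gamma$, then $U_{\gamma'}\subset U_\gamma$. Indeed, for $p$ interior to $T\in U_{\gamma'}$ we can write $\gamma'=c_1p+c_2\gamma$ with $c_1,c_2>0$. If $l_T(\gamma)>h(\gamma)$, then \eqref{convex} gives the contradiction $l_T(\gamma')>c_1h(p)+c_2h(\gamma)\geq h(\gamma')$.
\end{enumerate}

\emph{Step 2: moving one operator.} The triangle on the base has vertices $(0,0),(1,0),(0,1)$. For $j\gamma=(k,n)$, its operator at the base is
\[
L_{j\gamma}=s_\xi^k(-1)^{k+n}\cE_{-k,n}.
\]
So, in the formula of Lemma \ref{lem:strip}, applying $\Pi_{j\gamma}$ to $f$ amounts to applying $(-1)^j\delta_jL_{j\gamma}$ to $|V\rangle$.

Sum the first identity of Lemma \ref{lem:current} over $T\in U_\gamma$. By the second identity, the terms at edges interior to $U_\gamma$ cancel. Thus $L_{j\gamma}$ may be replaced by minus the sum of the operators at the remaining boundary edges of $U_\gamma$. These edges are of three kinds.
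\begin{itemize}
\item The edge from $(r,-b)$ to $(0,1)$, if it occurs. There $\det(\gamma,d)>0$, so the operator raises degree. Its pairing with the empty partition is zero.
\item An interior edge which is not a ray edge. We move the operator across it to $T'\notin U_\gamma$. By (ii), its monomial $s_{T'}^{j\gamma}$ has $h$-degree greater than $h(j\gamma)$.
\item The $i$th ray edge. The operator is $(-1)^j\varpi_i^j\,\cE_{0,-j}$, where $\varpi_i:=s_{i\gamma}/s_{(i-1)\gamma}$ has $h$-degree $h(\gamma)$. It is diagonal. If the edge is interior, we move it across as well.
\end{itemize}
The eigenvalue of $\cE_{0,-j}$ on the empty partition is $-1/\delta_j$. So, when the ray edges carry empty partitions, their total contribution to $(-1)^j\delta_jL_{j\gamma}$ is the power sum
\[
p_j(\varpi^\gamma):=\varpi_1^j+\dots+\varpi_{N_\gamma}^j.
\]

\emph{Step 3: products.} The function $b_m$ is a rational combination of terms $\Pi_{j_n\gamma_n}\cdots\Pi_{j_1\gamma_1}(1)$, where the slopes of $\gamma_1,\dots,\gamma_n$ weakly decrease. The operator adjacent to $|V\rangle$ is the one for $\gamma_n$, and we move it first.

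After that move, no triangle of $U_{\gamma_n}$ carries a moved operator. By (iii), the same is true of $U_{\gamma_{n-1}}$, so Step 2 applies to the next operator. We continue in this way.

At the end we have a finite sum of terms. Each is a product of monomials $s_T^{j\gamma}$ with a power series in the $Q_e$, and has $h$-degree at least $\sum_ih(j_i\gamma_i)$. This degree is attained only when every operator sits on a ray edge in its own direction and all ray edges carry empty partitions. The part of minimal degree is therefore $\prod_ip_{j_i}(\varpi^{\gamma_i})$ times the part of $V_\emptyset$ of $h$-degree zero.

After dividing by $V_\emptyset$, the part of $\ev{b_m}_0^\res$ of minimal $h$-degree is
\[
\prod_{c=j\gamma}\mathsf e_j(\varpi^\gamma)^{m_c}.
\]
Strict convexity of $h'$ gives $\varpi_1<\varpi_2<\cdots$. So the leading term of $\mathsf e_j(\varpi^\gamma)$ is $\varpi_1\cdots\varpi_j=s_{j\gamma}$.
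\end{proof}

\section{Integrality}\label{sec:int}

\subsection{The Basis}

\begin{lemma}\label{lem:bint}
The operators $B_c$ preserve $\Lambda\otimes\bZ[t]$.
\end{lemma}

\begin{proof}
We first show that $\Pi_{(k,n)}$ preserves $\Lambda\otimes\bQ[t]$. This is clear for $n=0$. Otherwise put $j=\gcd(k,n)$ and $\vartheta=\delta_n/\delta_1$, and let $A$ be the alphabet of $\Lambda$. Expand
\[
f[A-tA']=\sum_\lambda f_\lambda[A]\,\mathsf s_\lambda[A'],\qquad f_\lambda\in\Lambda\otimes\bQ[t].
\]
By \eqref{vertexop},
\[
\Pi_{(k,n)}f=\pm\frac{\delta_j}{\delta_n}\sum_\lambda f_\lambda[A]\;\mathsf s_\lambda[\vartheta]\;\mathsf h_{k+|\lambda|}[\vartheta A].
\]
The poles of $\delta_j/\delta_n$ in $\bC^*$ are simple, and they lie at roots of unity whose order $N$ divides $n$ but not $k$. At such a point $p_l[\vartheta]=\delta_{nl}/\delta_l$ vanishes unless $N$ divides $l$. Since $N$ cannot divide both $|\lambda|$ and $k+|\lambda|$, each summand vanishes there.

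The result is therefore a Laurent polynomial in $q^{1/2}$, invariant under $q^{1/2}\mapsto q^{-1/2}$. Its exponents have the parity of $j-n+(n-1)k$, which is even. So it is a polynomial in $t$.

It remains to show that $B_c$ preserves $\Lambda\otimes\bZ((q^{1/2}))$. Let $\gamma=(k,n)$ be primitive. By definition, $(-1)^{l(k+n+1)}\cE_{-lk,ln}$ is the Lie algebra action on the infinite wedge of $\Sigma^l$, where $\Sigma$ is a strictly triangular matrix with entries in $\bZ[q^{\pm1/2}]$. The generating series $\sum_j z^j\mathsf e_j$, evaluated at $p_l=\Pi_{l\gamma}$, therefore acts on covectors through the group action of the unipotent matrix
\[
(1+q^{1/2}z\Sigma)(1+q^{-1/2}z\Sigma)^{-1}.
\]
Its matrix elements in the basis of partitions are minors, so they are integral. Finally, $f\mapsto f^\flat$ is the substitution $A\mapsto\delta_1A$. This is an automorphism over $\bZ((q^{1/2}))$, where $\delta_1$ is a unit.
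\end{proof}

\subsection{Admissible Series}

The next proposition is a form of Mellit's theorem that convolution preserves admissible kernels \cite{Mel}. We prove the version we need by a graph expansion, an idea taken from that paper.

\begin{proposition}\label{prop:adm}
If $f\in(\Lambda_\cX\otimes\bZ[t])[[v]]$ vanishes at $v=0$, then $\ev{\Exp(f/t)}^\res$ is admissible.
\end{proposition}

\begin{proof}
Use one alphabet $y$ for each $S$. By Lemma \ref{lem:strip}, $\prod_SK_S^\res=\Exp(G/t)$, where $G$ is a symmetric series with coefficients in $\bZ[t]\{s\}[[v]]$. By Definition \ref{def:functional}, the functional is computed by letting $p_l$ act on $\Exp(G/t)$ as $l\,t_l\,\partial/\partial p_l(y)$ and then setting $y=0$. Write
\[
\ev{\Exp(f/t)}^\res=\Exp(F/t).
\]

Over $\bZ((q))$ the element $t$ is a unit. Plethystic exponentials and logarithms preserve integrality. So does the pairing just described, which is the Hall pairing composed with the substitution $A\mapsto tA$. Thus the coefficients of $F$ lie in $\bZ((q))$. They are also rational functions of $t$ whose denominators are products of the $t_l$. It suffices to show that they have no poles when $q$ is a root of unity.

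Expand $f$ and $G$ in power sums. By Wick's theorem, $\log\ev{\Exp(f/t)}^\res$ is a sum of weights $\mathrm{wt}(\Gamma)$ over connected bipartite graphs $\Gamma$, finitely many for each power of $v$. The weights are as follows.
\begin{itemize}
\item A vertex consists of a \emph{level} $k\geq1$ and a term $c_\mu p_\mu$ of $f$ or of $G$. It has weight $\Psi_k(c_\mu)/kt_k$, and it has half-edges of levels $k\mu_1,k\mu_2,\dots$.
\item An edge joins half-edges of the same level $l$ belonging to the same $S$. It has weight $lt_l$.
\item There is a symmetry factor, which is unchanged when all levels are multiplied by the same integer.
\end{itemize}
Let $k\Gamma$ be $\Gamma$ with all levels multiplied by $k$, and let $\mathrm b(\Gamma)$ be the first Betti number. Then $\Psi_k\mathrm{wt}(\Gamma)=k^{1-\mathrm b(\Gamma)}\mathrm{wt}(k\Gamma)$. M\"obius inversion gives
\[
\frac Ft=\sum_\Gamma\mathrm{wt}(\Gamma)\prod_p\big(1-p^{-\mathrm b(\Gamma)}\big),
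\]
where $p$ runs over the primes dividing the level of every vertex.

At a primitive $N$th root of unity, $t_l$ has a double zero if $N$ divides $l$ and is nonzero otherwise. For $N=1$, connectedness bounds the order of the pole of $\mathrm{wt}(\Gamma)$ by $2$, so $F$ is regular.

For $N>1$, mark the vertices whose levels are divisible by $N$. Every edge at a marked vertex has level divisible by $N$. If some vertex is unmarked, connectedness gives at least as many such edges as marked vertices, so $\mathrm{wt}(\Gamma)$ is regular. The same is true if all vertices are marked and $\mathrm b(\Gamma)\geq1$. In the remaining case $\Gamma$ is a tree with all vertices marked, and the product over $p$ vanishes.
\end{proof}

\section{Gluing}\label{sec:gluing}

\subsection{The Transfer Map}

Let $\Bbbk=\bQ((u))$ if $\star=\GW$, and $\Bbbk=\bQ((q))$ if $\star=\DT$. In the second case we write $R$ for the space $R'$ of Proposition \ref{prop:dtdeg}. Let $M$ be the image of $(R\otimes\Bbbk)[[v]]$ under $I^\res$.

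\begin{proposition}\label{prop:transfer}
The map $I^\res|_{v=0}$ is injective on $R\otimes\Bbbk$, and the $\ev{b_m}_0^\res$ form a basis of its image. The functional $\ev{-}^\star$ is well defined. There is a $v$-adically continuous $\Bbbk[[v]]$-linear map $\mathsf T^\star$ on $M$ such that
\[
\mathsf T^\star Z^\res(\cX)=Z^\star(\cX),\qquad\mathsf T^\star\ev f^\res=\ev f^\star\quad\text{for all }f.
\]
The map $\mathsf T^\GW$ is injective.
\end{proposition}

\begin{proof}
Fix $S$ and $k$. The series $\ev{b_m}^\res$ with $\deg m\leq k$ are combinations of coefficients of $K^\res_{S,N}$ of total degree at most $k$ in $y$. By part (b) of Proposition \ref{prop:gw} or \ref{prop:dtdeg}, the $\ev{b_m}_0^\res$ lie in the image of the part of $R_S\otimes\bF$ of degree at most $k$.

They are linearly independent by Proposition \ref{prop:leading}, and their number is at least the dimension of that part. So $I^\res|_{v=0}$ maps it isomorphically onto their span. Taking products over $S$, and using Proposition \ref{prop:leading} again, gives the first assertion over $\bF$. By induction on the degree in $v$, the map $I^\res$ is injective on $(R\otimes\bF)[[v]]$.

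Each $\Phi_\mu$ is now determined by the corresponding coefficient of $K^\res_{S,N}$. Both that coefficient and $I^\res$ are defined over $\Bbbk$. Hence so is $\Phi_\mu$, and the first assertion holds over $\Bbbk$. The properties in Lemma \ref{lem:strip} of being a symmetric power series, stable in $N$, pass to the $\Phi_\mu$ and then to $K^\star_{S,N}$. This justifies Definition \ref{def:functional}.

Put $\mathsf T^\star:=I^\star\circ(I^\res)^{-1}$. The two identities follow from (a) and (b), and the injectivity of $\mathsf T^\GW$ follows from (c).
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:dt}}

Grade curve classes by an ample divisor on $X$. There are finitely many effective classes of each degree. We construct elements
\[
f_\beta=\sum_{g,m}n_{g,\beta,m}\,t^g\,b_m\ \in\ \bigoplus_m\bZ[t]\,b_m
\]
by induction on the degree.

Suppose $f=\sum_{\deg\beta<d}f_\beta v^\beta$ has been found such that
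\[
Z^\res(\cX)-\ev{\Exp(f/t)}^\res
\]
vanishes in degrees less than $d$. For $d=1$ we take $f=0$. This difference lies in $M$. By Proposition \ref{prop:transfer}, its preimage under $I^\res$ also vanishes in degrees less than $d$. So for $\deg\beta=d$, its coefficient of $v^\beta$ is a finite sum
\[
\frac1t\sum_mc_m\ev{b_m}_0^\res,
\]
with uniquely determined $c_m\in\bQ((u))$.

The series $Z^\res(\cX)$ is admissible by \cite{IP,DIW}. The series $\ev{\Exp(f/t)}^\res$ is admissible by Lemma \ref{lem:bint} and Proposition \ref{prop:adm}. Since they agree below degree $d$, their difference in degree $d$ is the difference of their plethystic logarithms. Therefore
\[
\sum_mc_m\ev{b_m}_0^\res\in\bZ[t]\{s\}.
\]
Each $\ev{b_m}_0^\res$ also lies in $\bZ[t]\{s\}$. This follows by comparing the admissible series $\ev{\Exp(b_mv^\beta/t)}^\res$ and $\ev1^\res$ in the same way.

Among the $m$ with $c_m\neq0$, take the one for which $s^m$ is smallest. By Proposition \ref{prop:leading}, the coefficient of $s^m$ in the sum is $c_m$, so $c_m\in\bZ[t]$. Subtracting this term and repeating shows that every $c_m$ lies in $\bZ[t]$.

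Put $f_\beta=\sum_m c_mb_m$. Adding $f_\beta v^\beta$ to $f$ changes $\ev{\Exp(f/t)}^\res$ by $v^\beta\ev{f_\beta}_0^\res/t$ plus terms of higher degree. This completes the induction, and it also shows that $f_\beta$ is the only possible choice.

We have proved \eqref{main} for $\star=\res$, together with uniqueness. Applying the injective map $\mathsf T^\GW$ gives both statements for $\star=\GW$. This proves Theorem \ref{thm:main}.

For $\star=\res$, the coefficient of each monomial on either side of \eqref{main} is a rational function of $t$. The identity therefore remains valid after expansion in $q$. Applying $\mathsf T^\DT$ proves Theorem \ref{thm:dt}.\qed

\appendix

\section{Operators on Fock Space}\label{sec:fock}

Fock space is the charge zero part of the infinite wedge on a basis indexed by $\bZ+\frac12$. It has an orthonormal basis $|\lambda\rangle$, which we identify with the Schur functions. For $i\neq0$, let $\cE_{i,j}$ be the Lie algebra action of the matrix sending the basis vector of index $l$ to $q^{j(l+i/2)}$ times the one of index $l+i$. For $j\neq0$, let
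\[
\cE_{0,j}|\lambda\rangle=\sum_{l\geq1}q^{j(\lambda_l-l+1/2)}\,|\lambda\rangle,
\]
with the sum interpreted as a rational function. Then $\cE_{i,j}$ raises degree by $i$. For $k>0$ we have $\cE_{k,0}=p_k$ and $\cE_{-k,0}=k\,\partial/\partial p_k$.

These are the operators $\cE_{-i}(j\log q)$ of \cite[Section 2]{OP}. For $(i+i',j+j')\neq(0,0)$ they satisfy
\begin{equation}\label{comm}
[\cE_{i,j},\cE_{i',j'}]=\delta_{ji'-ij'}\,\cE_{i+i',j+j'},
\end{equation}
where $\delta_k=q^{k/2}-q^{-k/2}$ as before. Let $\omega|\lambda\rangle=|\lambda'\rangle$ and $\nabla|\lambda\rangle=\nabla(\lambda)|\lambda\rangle$. Directly from the definition,
\begin{equation}\label{conj}
\cE_{i,j}^*=\cE_{-i,j},\qquad\omega\,\cE_{i,j}\,\omega=(-1)^{i-1}\cE_{i,-j},\qquad\nabla\cE_{i,j}\nabla^{-1}=\cE_{i,j+i}.
\end{equation}
Finally, for $j\neq0$ the boson-fermion correspondence gives
\begin{equation}\label{vertexop}
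\sum_i\cE_{i,j}z^i=\frac1{\delta_j}\exp\Big(\sum_{k>0}\frac{\delta_{jk}}k\cE_{k,0}\,z^k\Big)\exp\Big(\sum_{k>0}\frac{\delta_{jk}}k\cE_{-k,0}\,z^{-k}\Big).
\end{equation}

\end{document}
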